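\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ent}{ent}

\begin{document}
\title[Point Ions, Quantum Electrons and Euler Equations]{Quasi-neutral Limits of Point Ions and Quantum Electrons\\ and Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the three-dimensional compressible Euler equations from $N$ point ions and $N$ quantum electrons with exact Coulomb forces. The electrons are in their many-body Gibbs state or ground state, and no equation of state or Boltzmann relation is postulated. The pressure in the limit is that of the ideal Fermi gas, which includes the isothermal law and the law $\rho^{5/3}$. The squared screening length $\eps$ may vanish at any rate $\eps\gg N^{-2/3}$. For fixed $\eps$ we obtain the Euler-Poisson system for ions, together with the Poisson-Boltzmann equation. At zero temperature we also derive these systems from the Schr\"odinger equation of all $2N$ particles, provided that an arbitrarily small generic potential is added and the mass ratio is sent to zero first. The main step identifies the exact many-body force on the ions with a Thomas-Fermi stress, uniformly over all ion configurations.
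\end{abstract}
\maketitle

\section{Introduction}

Our aim is to pass from point charges to a compressible fluid in three dimensions. Place $N$ ions at $X=(x_1,\dots,x_N)$ and $N$ electrons at $Y=(y_1,\dots,y_N)$ in $\T^3=\R^3/\mathbb Z^3$. Put $\mu_X=\frac1N\sum_j\delta_{x_j}$, and let $G$ be the mean-zero solution of $-\Delta G=\delta_0-1$. The \textit{Coulomb Hamiltonian with quasi-neutral scaling} is
\[
H_X=-\frac{h^2}{2}\sum_{a=1}^N\Delta_{y_a}+\frac{N}{2\eps}\mathscr W(X,Y),\qquad
\mathscr W=\iint_{x\ne y}G(x-y)\,(\mu_X-\mu_Y)^{\otimes2}(dx\,dy).
\]
It acts on $\bigwedge^NL^2(\T^3;\mathbb C^q)$, where $q$ is the number of spin states. At temperature $\theta\ge0$, the free energy per ion is
\[
U(X)=\frac1N\min_\Gamma\big\{\tr(H_X\Gamma)-\theta S(\Gamma)\big\}-\zeta .
\]
Here $\Gamma$ runs over density operators, $S$ is the von Neumann entropy, and $\zeta$ is a constant fixed below. Let $\Gamma_X$ be the Gibbs state, or the normalized projection onto the ground states if $\theta=0$. Its one-body probability density is denoted by $m_X$. The ions obey the von Neumann equation
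\begin{equation}\label{vN}
i\hbar\,\partial_tR=[\mathscr H,R],\qquad \mathscr H=-\frac{\hbar^2}{2}\sum_{j=1}^N\Delta_{x_j}+NU(X).
\end{equation}
This is the Born-Oppenheimer dynamics, with Mermin's free energy \cite{Me} when $\theta>0$. Its well-posedness is treated in \S\ref{s:wp}.

Ben-Porat, Chen and Yuan \cite{BCY} studied \eqref{vN} with $U$ replaced by the energy of the Poisson-Boltzmann equation $-\eps\Delta V=\mu_X-e^V$. They obtained the isothermal Euler equations in one dimension, assuming $e^{1/\eps}/(\eps N^2)\to0$. Their $N$-body model has no counterpart for point ions in three dimensions. Indeed, the spherical means of $V$ at distance $r$ from an ion would grow like $1/r$, so $e^V$ could not be integrable. We therefore return to the quantum electrons and derive the Boltzmann relation from them.

The regime is described by
\[
\lambda=hN^{1/3},\qquad \alpha=\frac1{\eps Nh}=\frac1{\lambda\eps N^{2/3}} .
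\]
The first number measures the degeneracy of the electrons. The second is the Coulomb energy of two charges one de Broglie wavelength apart. We assume $\eps,\hbar,\lambda\in(0,1]$, $\theta\in[0,1]$ and $\max\{\theta,\lambda\}=1$. The last condition fixes the unit of energy. The pressure of the ideal Fermi gas is
\[
\Pi(v)=\frac{q}{(2\pi\lambda)^3}\int_{\R^3}\theta\log\big(1+e^{(v+\zeta-|p|^2/2)/\theta}\big)\,dp ,
\]
where $\theta\log(1+e^{x/\theta})$ means $x_+$ if $\theta=0$. We choose $\zeta$ so that $\Pi'(0)=1$.

Fix limiting values $\eps_*,\theta_*,\lambda_*\in[0,1]$ with $\max\{\theta_*,\lambda_*\}=1$. Let $\Pi_*$ be the corresponding pressure, with $\Pi_*(v)=e^v$ if $\lambda_*=0$. The limit system is
\begin{equation}\label{EP}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_tu+u\cdot\nabla u+\nabla\phi=0,\\
-\eps_*\Delta\phi=\rho-\Pi_*'(\phi).
\end{cases}
\end{equation}
For $\eps_*=0$ we have $\rho\nabla\phi=\nabla\Pi_*(\phi)$, and these are the compressible Euler equations. Given a solution, set
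\[
\omega=|\eps-\eps_*|+\max_{k\le2}\|(\Pi-\Pi_*)^{(k)}(\phi)\|_{L^\infty_{t,x}} .
\]
This number tends to zero as $(\eps,\theta,\lambda)\to(\eps_*,\theta_*,\lambda_*)$.

Write $\langle A\rangle=\tr(AR(t))$ and $\pi_j=-i\hbar\nabla_{x_j}-u(t,x_j)$. The \textit{modulated energy} is
\begin{gather*}
\mathcal E(t)=\mathcal K(t)+\langle\cU(t,\cdot)\rangle,\qquad \mathcal K=\frac1{2N}\sum_j\langle|\pi_j|^2\rangle,\\
\cU(t,X)=U(X)-\int\phi\,d\mu_X+\int\Big(\Pi(\phi)+\frac\eps2|\nabla\phi|^2\Big).
\end{gather*}
The ion density and current are defined by
\[
\int\varphi\rho_N=\frac1N\sum_j\langle\varphi(x_j)\rangle,\qquad \int a\cdot J_N=\frac1N\sum_j\operatorname{Re}\langle a(x_j)\cdot(-i\hbar\nabla_{x_j})\rangle .
\]
We denote the dual norm of $W^{1,\infty}(\T^3)$ by $\|\cdot\|_*$.

\begin{thm}\label{main}
Let $(\rho,u,\phi)$ solve \eqref{EP}, with $u,\phi\in C^3([0,T]\times\T^3)$, $\rho(t)$ a positive probability density, and $\Pi_*'(\phi)>0$. There are $c,C>0$, depending only on $q$, $T$, the limiting parameters and this solution, with the following property. If $\alpha+\omega\le c$, then every solution of \eqref{vN} with finite initial kinetic energy satisfies, on $[0,T]$,
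\begin{multline*}
|\mathcal E(t)|+\mathcal K(t)+\|\rho_N-\rho\|_*^2+\|J_N-\rho u\|_*^2+\big\langle\|m_X-\Pi_*'(\phi)\|_*^2\big\rangle\\
\le C\big(\mathcal E(0)_++\alpha^{1/12}+\omega^2+\hbar^2\big).
\end{multline*}
\end{thm}

Initial data with $\mathcal E(0)\le C(\hbar+\alpha^{1/6}+\omega^2)$ are constructed in \S\ref{s:data} for every such solution, with or without vorticity. The following cases are included.
\begin{enumerate}
\item[(a)] If $\theta=1$ and $\lambda,\eps\to0$, the limit is the isothermal Euler system. Every rate $\eps\gg N^{-2/3}$ is allowed, on letting $\lambda$ vanish slowly enough.
\item[(b)] If $\theta=1$, $\lambda\to0$ and $\eps$ is fixed, the limit is the Euler-Poisson system for ions, with $-\eps\Delta\phi=\rho-e^\phi$. The electron density converges to $e^\phi$.
\item[(c)] If $\theta=0$ and $N^{-2/3}\ll\eps\ll1$, the limit is the Euler system with pressure $\frac15(6\pi^2/q)^{2/3}\rho^{5/3}$.
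\end{enumerate}

Like \cite{BCY}, Theorem \ref{main} takes the electrons to be in equilibrium. Our second result removes this assumption at zero temperature. Let $\theta=0$ and $q=1$, and consider
\begin{equation}\label{full}
i\hbar\,\partial_t\Psi=\Big(-\frac{\hbar^2}2\sum_j\Delta_{x_j}+H_X+B(Y)\Big)\Psi .
\end{equation}
Here $\hbar^2/h^2$ is the mass ratio and $B$ is a real symmetric function in $C^2(\T^{3N})$. We let $\|B\|_{C^2}$ be the largest supremum norm of a partial derivative of order at most two. Let $\mathcal O$ be the set of configurations of $N$ distinct points. Let $\mathcal C_B\subset\mathcal O$ be the set on which the lowest eigenvalue of $H_X+B$ is degenerate, and let $\psi_X$ be the ground state elsewhere. We call $B$ \textit{non-crossing} if $\mathcal C_B$ has zero $(3N-1)$-dimensional Hausdorff measure. Fix $g\in C_c^\infty(\R^{3N})$ with $\|g\|_2=1$, and take
\begin{equation}\label{packet}
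\Psi|_{t=0}=\hbar^{-3N/4}g\Big(\frac{X-X^0}{\sqrt\hbar}\Big)e^{iv^0\cdot(X-X^0)/\hbar}\,\psi_{X^0}(Y).
\end{equation}

\begin{thm}\label{unitary}
Let $\theta=\theta_*=0$ and $q=1$, and let $(\rho,u,\phi)$, $\alpha$ and $\omega$ be as in Theorem {\rm\ref{main}}.
\begin{enumerate}
\item[\rm(i)] For each $N$, the non-crossing potentials form a residual, hence dense, set.
\item[\rm(ii)] Let $B$ be non-crossing with $\|B\|_{C^2}\le1/N$. For almost every $(X^0,v^0)$, the ion density $\rho_N$, ion current $J_N$ and electron density $m_N$ of the solution of \eqref{full}--\eqref{packet} satisfy
\[
\limsup_{\hbar\to0}\sup_{t\le T}\Big(\|\rho_N-\rho\|_*^2+\|J_N-\rho u\|_*^2+\|m_N-\Pi_*'(\phi)\|_*^2\Big)\le C\big(\mathcal E^0_++\alpha^{1/12}+\omega^2\big),
\]
where $\mathcal E^0=\frac1{2N}\sum_j|v_j^0-u(0,x_j^0)|^2+\cU(0,X^0)$ and $C$ is independent of $N$ and $B$.
\end{enumerate}
\end{thm}

By \S\ref{s:data}, $\mathcal E^0\le C(\alpha^{1/6}+\omega^2)$ on a nonempty open set of data. Thus the Euler equations in (c) arise from a unitary evolution, with no noise and no ergodic hypothesis. This statement has two limitations. The mass ratio vanishes first, at a rate that we do not control. Also, although $B$ may be as small as we please, we do not prove that $B=0$ is non-crossing; that would be the von Neumann-Wigner rule for this Hamiltonian. Both theorems concern cold ions and smooth flows, and we have not optimized the exponents.

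\smallskip
We now compare with earlier work. The modulated energy method for quasi-neutral limits is due to Brenier \cite{Br} and, for Boltzmann electrons, to Han-Kwan \cite{HK}. Serfaty and Duerinckx \cite{Se} extended it to point charges. For one species, it gives the pressureless Euler-Poisson system \cite{Se,GP} and the incompressible Euler equations \cite{HI,Ro,RS}. The range $\eps\gg N^{-2/3}$ is the one reached in that setting in \cite{RS}.

For ions in three dimensions, Griffin-Pickering and Iacobelli \cite{GI} and Griffin-Pickering \cite{Gr} derived the Vlasov-Poisson system from smeared charges, with the Boltzmann relation assumed. The radius in \cite{Gr} is $N^{-\beta}$ with $\beta<1/3$, and the case of point ions is posed there as an open problem. These results allow warm ions, which ours do not. Derivations of the Boltzmann relation such as \cite{BGNS,FG} start from collisional kinetic equations.

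Nachtergaele and Yau \cite{NY} obtained the compressible Euler equations for fermions with short-range forces, under unproved assumptions on the dynamics. For bosons, the pressure $\rho^2$ was obtained from short-range repulsion in \cite{CSWZ,CSZ}. We know of no earlier derivation of a compressible fluid from point ions and many-body electrons with Coulomb forces.

Thomas-Fermi asymptotics for \textit{energies} are classical; see \cite{LSi,GS,LMT}. Here we need \textit{forces}, and we need them for all configurations, including those in which ions cluster. The difficulty is the shear stress of the electrons. In a general state it is of the order of the square root of the modulated energy, which is too large for Gr\"onwall's inequality. We show that $U$ is semiconcave when ions and electrons are transported together, with a constant controlled by $U$ itself. The energy asymptotics can then be differentiated, as in Griffiths' lemma in statistical mechanics. The resulting kinetic stress is a scalar pressure (Proposition \ref{force}).

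Section \ref{s:tools} contains the electrostatic and semi-classical estimates, and Section \ref{s:pressure} computes the force. Theorems \ref{main} and \ref{unitary} are proved in Sections \ref{s:limit} and \ref{s:mass}. Sections \ref{s:data} and \ref{s:wp} deal with initial data and well-posedness.

\section{Electrostatic and Semi-Classical Estimates}\label{s:tools}

From now on $\delta=\alpha^{1/6}$ is small. Constants are independent of $N,\eps,\hbar,h,\theta$ and of the configuration. We often use $h^2=\alpha\eps\lambda^3\le\alpha$ and $N\ge1/\alpha$.

We begin with the ideal gas. Let $\xi$ be a random variable with density $(2+2\cosh\xi)^{-1}$. Then $\theta\log(1+e^{x/\theta})=\mathbb E(x+\theta\xi)_+$, so that
\begin{equation}\label{mix}
\Pi(v)=q\lambda^{-3}\,\mathbb E\,\Lambda(v+\zeta+\theta\xi),\qquad \Lambda(v)=\frac{(2v_+)^{5/2}}{30\pi^2}.
\end{equation}
Let $f(m)=\sup_v(vm-\Pi(v))$ and $P=mf'-f$. If $m=\Pi'(v)$, then $P(m)=\Pi(v)$ and $vm=f(m)+\Pi(v)$.

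The function $F(z)=\mathbb E\Lambda(z+\xi)$ has positive derivatives up to order three. For $k\le3$, $F^{(k)}(z)\sim ce^z$ as $z\to-\infty$ and $F^{(k)}(z)\sim c_kz^{5/2-k}$ as $z\to+\infty$. With \eqref{mix}, this gives the convergence $\omega\to0$ claimed above. Since $f''=1/\Pi''$ and $P''=f''(1-\Pi'\Pi'''/\Pi''^2)$, it also gives
\begin{equation}\label{gas}
P\asymp m^2f''\asymp\theta m+\lambda^2m^{5/3},\qquad |P''|+m|f'''|\le Cf''.
\end{equation}
For $\theta=0$ these bounds are explicit. Because $\max\{\theta,\lambda\}=1$ and $f'(1)=0$, they imply
\begin{equation}\label{gas2}
\Pi(0)\le C,\qquad \Pi'\le C(1+\Pi),\qquad f\ge cP-C.
\end{equation}
Write $f(m|n)=f(m)-f(n)-f'(n)(m-n)$, and likewise for $P$. For $n$ in a compact subset of $(0,\infty)$, Taylor's formula yields
\begin{equation}\label{rel}
|P(m|n)|\le Cf(m|n),\qquad f(m|n)\ge
\begin{cases}c(m-n)^2,&|m-n|\le n/2,\\ c(1+m),&|m-n|>n/2.\end{cases}
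\end{equation}

Next, let $Z=(z_j)\in\mathcal O$. Let $d_j$ be the distance from $z_j$ to its nearest neighbor, and let $D_Z(y)=\min_j|y-z_j|$. For a possibly signed $m\in L^{5/3}$ with $\int m=1$, put
\begin{gather*}
\mathscr E(Z,m)=\iint_{x\ne y}G(x-y)(\mu_Z-m)^{\otimes2}(dx\,dy),\\
\sigma(Z)=\frac1{\eps N^2}\sum_j\frac1{d_j},\qquad M(m)=\|m\|_1+\lambda^2\int|m|^{5/3}.
\end{gather*}
For $\nu$ of mean zero, write $\|\nu\|_{-1}^2=\iint G\,d\nu\,d\nu$. Since $\int_{D_Z<h}D_Z^{-5/2}\le CNh^{1/2}$, H\"older's inequality gives
\begin{equation}\label{holder}
\frac1{\eps N}\int\frac{|m|}{D_Z}\le C\alpha M(m).
\end{equation}

The first lemma uses the decomposition of Fefferman and de la Llave \cite{FL}.

\begin{lem}\label{FdL}
$\eps^{-1}\mathscr E(Z,m)\ge c\,\sigma(Z)-C\alpha M(m)$.
\end{lem}

\begin{proof}
On $\R^3$ we have $(4\pi|x|)^{-1}=(2\pi)^{-2}\int_0^\infty(1_{B_r}*1_{B_r})(x)\,r^{-5}dr$. Let $G_s$ be the periodization of the part $r<h$, and let $G_l=G-G_s$. Since $|\widehat{1_{B_r}}(k)|\le Cr|k|^{-2}$, we have $0\le\widehat G_l(k)\le C\min\{|k|^{-2},h^{-2}|k|^{-4}\}$ for $k\neq0$. Hence $G_l$ contributes at least $-G_l(0)/N\ge-C/(Nh)$ to $\mathscr E$.

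Let $n$ be the number of points of $Z$ in $B(z,r)$. Put $\bar n=N\int_{B(z,r)}m$ and $b=N\int_{B(z,r)}|m|$. The contribution of $G_s$ is
\[
\frac1{4\pi^2N^2}\int_0^h\frac{dr}{r^5}\int\big((n-\bar n)^2-n\big)\,dz .
\]
We claim that
\[
(n-\bar n)^2-n\ge\tfrac12n1_{n\ge2}-2b1_{n\ge1}-Cb^{5/3}.
\]
This is clear for $n\le1$. If $n\ge2$ and $b\le\frac14$, the left side is at least $n(n-1-2b)\ge n/2$. If $b>\frac14$, it is at least $n-2b-1\ge n-6b$.

Now $\int n1_{n\ge2}\,dz\ge cr^3\#\{j:d_j\le r\}$, so the first term integrates to at least $c\sum_j(1/d_j-1/h)$. The second integrates to at most $CN\int|m|/D_Z$ in absolute value. By Jensen's inequality, the third integrates to at most $ChN^{5/3}\int|m|^{5/3}$. Divide by $\eps N^2$ and use \eqref{holder}.
\end{proof}

Call radii $r_j\le h$ \textit{admissible} for $X$ if the balls $B(x_j,r_j)$ are disjoint. Let $\mu_X^r$ be obtained from $\mu_X$ by spreading each charge uniformly over its ball, and set
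\[
\Sigma_r=\frac3{20\pi\eps N^2}\sum_j\frac1{r_j}.
\]

\begin{lem}\label{smear}
For admissible radii,
\[
\Big|\frac1{2\eps}\mathscr E(X,m)-\frac1{2\eps}\|\mu_X^r-m\|_{-1}^2+\Sigma_r\Big|\le C\alpha M(m).
\]
\end{lem}

\begin{proof}
We use Newton's theorem and the fact that $\Delta G=1$ away from $0$. The potential of a uniform unit charge on $B(0,r)$ is $G+r^2/10-f_r$, where $0\le f_r\le(4\pi|x|)^{-1}1_{|x|<r}$. Thus two disjoint balls interact through $G(x_i-x_j)+(r_i^2+r_j^2)/10$. The self-energy of a ball is $3/(10\pi r)+O(1)$. Expand the square. The terms containing $f_{r_j}$ are bounded by \eqref{holder}, and the other errors by $C\eps^{-1}(h^2\|m\|_1+1/N)$.
\end{proof}

For an $N$-electron state $\Gamma$ with one-body probability density $m_\Gamma$, put
\[
\mathcal T(\Gamma)=\frac{h^2}{2N}\tr\Big(\sum_a-\Delta_{y_a}\Big)\Gamma,\qquad \mathcal A(\Gamma)=\mathcal T(\Gamma)-\frac\theta NS(\Gamma)-\zeta .
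\]
The Lieb-Thirring inequality \cite{LSe}, localized to the torus, states that $\int\rho_\gamma^{5/3}\le C\tr(1-\Delta)\gamma$ for $0\le\gamma\le1$. Hence
\begin{equation}\label{LT}
M(m_\Gamma)\le C(1+\mathcal T(\Gamma)).
\end{equation}
Writing $\langle\cdot\rangle_\Gamma$ for the expectation in $\Gamma$, we have the exact identity
\begin{equation}\label{split}
\langle\mathscr W\rangle_\Gamma=\mathscr E(X,m_\Gamma)+\langle\mathscr E(Y,m_\Gamma)\rangle_\Gamma .
\end{equation}

The next bound has the sharp semi-classical leading term. Inequalities of this type with a gradient of the \textit{density} are proved in \cite{Na,SS}. We need the gradient of the \textit{potential}, because that is what the field energy controls. The decomposition over energies follows Rumin \cite{Ru}. Set
\[
Q(V)=\int\big(\Pi(V)+\eps|\nabla V|^2\big).
\]

\begin{lem}\label{lower}
For $V\in H^1(\T^3)$ and every $\Gamma$ of finite kinetic energy,
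\[
\mathcal A(\Gamma)-\int Vm_\Gamma\ge-\int\Pi(V)-C\delta(1+Q(V)),\qquad \mathcal A(\Gamma)\ge\tfrac12\mathcal T(\Gamma)-C.
\]
\end{lem}

\begin{proof}
\textbf{1}. Let $p=-ih\nabla$ on $L^2(\T^3)$. Using only $h\le\delta^{3/2}$, we show that
\begin{equation}\label{weyl}
\tr\big(\tfrac12p^2-V\big)_-\le(1+C\delta)h^{-3}\int\Lambda(V+\delta)+C\delta^{-9/2}h^{-1}\|\nabla V\|_2^2 .
\end{equation}
For $E\ge\delta$, define the operators
\[
a=\min\Big\{1,\frac{(V-E)_+}{\delta E}\Big\},\qquad \chi=\min\Big\{1,\frac{(|p|-\sqrt{2E})_+}{\delta\sqrt{2E}}\Big\}.
\]
Since $\chi a=a\chi+[\chi,a]$ and $0\le a\le1$,
\[
a^2\le a(1-\chi^2)a+(1+\delta)\chi^2+2\delta^{-1}[\chi,a]^*[\chi,a].
\]
The number of Fourier modes on which $\chi\ne1$ is at most $\nu_E=(1+C\delta)h^{-3}\Lambda'(E)$, because $h\le\delta\sqrt E$. Therefore $\tr a(1-\chi^2)a\le\nu_E|\{V>E\}|$, and
\[
\|[\chi,a]\|_{\rm HS}^2=\sum_{k,l}|\hat a(l)|^2|\chi(hk+hl)-\chi(hk)|^2\le\frac{\nu_Eh^2}{\delta^2E}\|\nabla a\|_2^2 .
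\]
Thus, for $0\le\gamma\le1$,
\[
\tr\gamma\big(a^2-(1+\delta)\chi^2\big)\le\nu_E|\{V>E\}|+\frac{C}{\delta^5hE^{3/2}}\int_{E<V<(1+\delta)E}|\nabla V|^2 .
\]
Integrate over $E\ge\delta$, using $\int a^2dE\ge V/(1+\delta)-\delta$ and $\int\chi^2dE\le p^2/2$. We obtain
\[
\tr\gamma\Big(\frac V{1+\delta}-\delta-(1+\delta)\frac{p^2}2\Big)\le(1+C\delta)h^{-3}\int\Lambda(V)+C\delta^{-9/2}h^{-1}\|\nabla V\|_2^2 .
\]
Replacing $V$ by $(1+\delta)^2(V+\delta)$ gives \eqref{weyl}.

\smallskip
\textbf{2}. The Gibbs variational principle on Fock space gives
\[
\mathcal A(\Gamma)-\int Vm_\Gamma\ge-\frac qN\,\mathbb E\tr\big(\tfrac12p^2-V-\zeta-\theta\xi\big)_- .
\]
By \eqref{weyl} and \eqref{mix}, the right side is at least
\[
-(1+C\delta)\int\Pi(V+\delta)-C\delta^{-9/2}\alpha\eps\|\nabla V\|_2^2 .
\]
The first claim follows, since $\alpha=\delta^6$ and $1+\Pi(V+\delta)\le e^{C\delta}(1+\Pi(V))$ by \eqref{gas2}. For the second, repeat the argument with $V=0$ and with $h/\sqrt2$ in place of $h$.
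\end{proof}

For the upper bound we use the one-body trial state of Lewin, Lieb and Seiringer \cite{LLS}. We then fix the particle number by maximum-entropy sampling \cite{CDL}, which replaces Lieb's variational principle \cite{Li} at positive temperature.

\begin{lem}\label{upper}
If $m$ is a probability density with $\sqrt m\in H^1$, then for all $X\in\mathcal O$
\[
U(X)\le\int f(m)+\frac1{2\eps}\mathscr E(X,m)+C\delta\Big(1+\int P(m)\Big)+\frac{Ch^2}{\delta^2}\|\nabla\sqrt m\|_2^2 .
\]
\end{lem}

\begin{proof}
\textbf{1}. Let $\ent(n)=-n\log n-(1-n)\log(1-n)$. Let $n_t(p)$ be the Fermi-Dirac distribution of the ideal gas at density $t$. Its free energy density is $f(t)$ and its kinetic energy density is $\frac32P(t)$. For $k\in2\pi\mathbb Z^3$, let $\bar n_t(k)$ be the average of $n_t(h\,\cdot)$ over $k+[-\pi,\pi]^3$. Then $q\sum_k\bar n_t(k)=Nt$. Concavity of $\ent$ and Young's inequality give
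\begin{equation}\label{cell}
\frac qN\sum_k\Big[\Big(\frac{h^2|k|^2}2-\zeta\Big)\bar n_t(k)-\theta\ent(\bar n_t(k))\Big]\le f(t)+C\delta P(t)+\frac{Ch^2t}\delta .
\end{equation}
Take a real $\eta\in C_c^\infty(1,1+\delta)$ with $\int\eta^2=1$ and $\int\eta'^2\le C\delta^{-2}$. Put $\eta_t(x)=\eta(t/m(x))$ and
\[
\gamma=\int_0^\infty\eta_t\,\bar n_t(-i\nabla)\,\eta_t\,\frac{dt}t\quad\text{on }L^2(\T^3;\mathbb C^q).
\]
We have
\[
\int\eta_t^2\,dt=m,\qquad \int\eta_t^2\,\frac{dt}t\le\int\eta(s)^2\frac{ds}s<1,\qquad \int|\nabla\eta_t|^2dt\le C\delta^{-2}|\nabla\sqrt m|^2.
\]
So $\gamma\ge0$, $\|\gamma\|<1$, and $\gamma$ has density $Nm$. Jensen's inequality in an eigenbasis of $\gamma$ (the Berezin-Lieb inequality) gives
\[
\tr\ent(\gamma)\ge q\int\|\eta_t\|_2^2\sum_k\ent(\bar n_t(k))\,\frac{dt}t .
\]
Also $\|\nabla(\eta_te^{ik\cdot x})\|_2^2=|k|^2\|\eta_t\|_2^2+\|\nabla\eta_t\|_2^2$. Combine these facts with \eqref{cell} and $\partial_s(f(sm)/s)=P(sm)/s^2$. The result is
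\begin{equation}\label{onebody}
\frac1N\tr\Big[\Big(\frac{p^2}2-\zeta\Big)\gamma-\theta\ent(\gamma)\Big]\le\int f(m)+C\delta\Big(1+\int P(m)\Big)+\frac{Ch^2}{\delta^2}\|\nabla\sqrt m\|_2^2 .
\end{equation}

\smallskip
\textbf{2}. Keep the first $K$ eigenvalues of $\gamma$ and add the discarded mass to the first one. As $K\to\infty$, the kinetic energy and the entropy converge, and the density converges in $L^3$. We may therefore suppose that $\gamma=\sum_{i\le K}n_i|e_i\rangle\langle e_i|$, with $0<n_i<1$ and $\sum n_i=N$.

The vector $(n_i)$ lies in the relative interior of the convex hull of the indicators of $N$-element sets. Hence
\[
L(z)=\log\sum_{|I|=N}\prod_{i\in I}z_i-\sum_in_i\log z_i
\]
attains its minimum on $(0,\infty)^K$. At a minimizer, the law $\mathbb P(I)\propto\prod_{i\in I}z_i$ on $N$-element sets has marginals $n_i$ and entropy $L(z)$. Newton's inequalities for the elementary symmetric polynomials in the other variables give $\mathbb P(i,j\in I)\le n_in_j$ for $i\ne j$.

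Since $L$ is scale invariant, we may assume $\sum z_i/(1+z_i)=N$. If a sum of independent Bernoulli variables has an integer mean, that mean is its most likely value \cite{Da}. By Chebyshev's inequality, it then has probability at least $c/\sqrt N$. Consequently,
\[
L(z)\ge\sum_i\big(\log(1+z_i)-n_i\log z_i\big)-\tfrac12\log N-C\ge\tr\ent(\gamma)-\tfrac12\log N-C .
\]

\smallskip
\textbf{3}. Let $\Gamma$ be the mixture of the Slater determinants $\bigwedge_{i\in I}e_i$ with weights $\mathbb P(I)$. Its one-body matrix is $\gamma$ and its entropy is $L(z)$. For a suitable constant $C_G$, the kernel $G+C_G$ is nonnegative and positive definite. Dropping the exchange terms and using $\mathbb P(i,j\in I)\le n_in_j$, we get
\[
\Big\langle\sum_{a\ne b}(G(y_a-y_b)+C_G)\Big\rangle_\Gamma\le N^2\iint(G(x-y)+C_G)\,m(x)m(y)\,dx\,dy .
\]
This says that $\langle\mathscr E(Y,m)\rangle_\Gamma\le C_G/N$. The lemma follows from \eqref{split} and \eqref{onebody}.
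\end{proof}

\section{The Pressure of the Electrons}\label{s:pressure}

Fix $X\in\mathcal O$. By \eqref{split},
\begin{equation}\label{Usplit}
U(X)=\mathcal A(\Gamma_X)+\frac1{2\eps}\mathscr E(X,m_X)+\frac1{2\eps}\langle\mathscr E(Y,m_X)\rangle_{\Gamma_X}.
\end{equation}
Apply Lemma \ref{FdL} to both Coulomb terms, and use Lemma \ref{lower} and \eqref{LT}. For small $\alpha$, we find $C_0$ such that $\cR(X):=U(X)+C_0\ge1$ and
\begin{equation}\label{apriori}
\mathcal T(\Gamma_X)+M(m_X)+\sigma(X)+\langle\sigma(Y)\rangle_{\Gamma_X}\le C\cR(X),\qquad \eps^{-1}\langle\mathscr W\rangle_{\Gamma_X}\le C\cR(X).
\end{equation}

For admissible radii and $\Phi\in H^1$, define
\[
\cJ_{X,r}(\Phi)=\int\Phi\,d\mu_X^r-\int\Pi(\Phi)-\frac\eps2\|\nabla\Phi\|_2^2 .
\]
In \eqref{Usplit}, we bound the first term by Lemma \ref{lower}, the second by Lemma \ref{smear} and the third by Lemma \ref{FdL}. Completing the square gives
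\begin{equation}\label{dual}
U(X)\ge\cJ_{X,r}(\Phi)-\Sigma_r+\frac1{2\eps}\|\mu_X^r-m_X+\eps\Delta\Phi\|_{-1}^2-C\delta\big(\cR(X)+Q(\Phi)\big).
\end{equation}

We now choose $r_j=\min\{\delta h,d_j/4\}$ and drop the subscripts on $\cJ$ and $\Sigma$. Then
\begin{equation}\label{self}
\Sigma\le C\sigma(X)+C\delta^5\le C\cR .
\end{equation}
The concave functional $\cJ$ has a maximizer $V\in H^1$, because $\Pi(v)-v\to\infty$ as $|v|\to\infty$. It satisfies
\begin{equation}\label{TF}
-\eps\Delta V=\mu_X^r-m,\qquad m=\Pi'(V),\qquad \cJ(V)=\int f(m)+\frac\eps2\|\nabla V\|_2^2 .
\end{equation}
In particular $\int m=1$ and $V\in W^{2,4}\subset C^1$. In Sections \ref{s:pressure} and \ref{s:limit}, $V$ and $m$ denote these functions.

\begin{lem}\label{energy}
We have $Q(V)+M(m)\le C\cR$ and
\[
|U(X)-\cJ(V)+\Sigma|+\eps^{-1}\|m_X-m\|_{-1}^2\le C\delta\cR .
\]
\end{lem}

\begin{proof}
By \eqref{gas2}, $\cJ(V)\ge cQ(V)-C$. So \eqref{dual} with $\Phi=V$, together with \eqref{self}, gives $Q(V)\le C\cR$. Then $M(m)\le C\cR$ by \eqref{gas}. In view of \eqref{dual}, it remains to prove $U\le\cJ(V)-\Sigma+C\delta\cR$.

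By \eqref{mix} and the Cauchy-Schwarz inequality,
\[
|\nabla\sqrt m|^2=\frac{\Pi''(V)^2}{4\Pi'(V)}|\nabla V|^2\le C\lambda^{-3}\,\mathbb E\big[W^{-1/2}1_{W>0}\big]|\nabla V|^2,\qquad W=V+\zeta+\theta\xi .
\]
For fixed $\xi$ and $\kappa>0$, test \eqref{TF} with $\int_\kappa^1\tau^{-1/2}1_{\tau<W}\,d\tau$, which takes values in $[0,2]$. Letting $\kappa\to0$ gives $\eps\int_{0<W<1}W^{-1/2}|\nabla V|^2\le2$. Hence
\[
h^2\|\nabla\sqrt m\|_2^2\le\frac{Ch^2}{\lambda^3\eps}\big(1+\eps\|\nabla V\|_2^2\big)\le C\alpha\cR .
\]
Lemmas \ref{upper} and \ref{smear} now give the upper bound.
\end{proof}

Let $u\in C^2(\T^3;\R^3)$ and $X_s=(x_j+su(x_j))_j$. Constants may now depend on $\|u\|_{C^2}$. Fix a smooth cutoff $\beta$ that equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. Given disjoint balls $B(z_i,2r_i)$, define the \textit{rigid modification}
\[
\tilde u(x)=u(x)+\sum_i\beta\Big(\frac{x-z_i}{r_i}\Big)\big(u(z_i)-u(x)\big).
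\]
Then $\|D\tilde u\|_\infty\le C$, whatever the radii. So, for $|s|\le s_0$ with $s_0$ independent of the balls, $\Theta_s=\mathrm{id}+s\tilde u$ is a diffeomorphism. It translates each $B(z_i,r_i)$ by $su(z_i)$. Smearing at the nearest-neighbor scale goes back to Onsager, and is used with transport in \cite{Se}.

\begin{lem}\label{concave}
There is a number $b=b(X)$ with $|b|\le C\cR(X)$ such that
\[
U(X_s)\le U(X)+sb+Cs^2\cR(X)\qquad\text{for }|s|\le s_0 .
\]
In particular, $b=\sum_ju(x_j)\cdot\nabla_{x_j}U(X)$ wherever $U$ is differentiable.
\end{lem}

\begin{proof}
As a trial state at $X_s$, take the unitary transport of $\Gamma_X$ by $T_s=\mathrm{id}+su$ in every electron variable. The entropy is unchanged. The one-body kinetic form becomes
\[
\frac{h^2}2\int\big|DT_s^{-\top}\big(\nabla\psi-\tfrac12\psi\nabla\log\det DT_s\big)\big|^2 .
\]
So the first two $s$-derivatives of the kinetic energy per particle are bounded by $C(\mathcal T+h^2)\le C\cR$.

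The Coulomb energy becomes $\frac1{2\eps}\langle\mathscr W(X_s,Y_s)\rangle_{\Gamma_X}$. Fix $Y$ and let $(z_i)$ be the list of all $2N$ points. Let $d_i'$ be the nearest-neighbor distances in this list, and put $r_i'=\min\{h,d_i'/4\}$. Let $\nu$ be $\mu_X-\mu_Y$ smeared with these radii, and let $\Theta_s$ be the associated rigid transport. By the computation in Lemma \ref{smear},
\[
\mathscr W(X_s,Y_s)=\|\Theta_{s\#}\nu\|_{-1}^2-c(r'),\qquad |c(r')|\le\frac C{N^2}\sum_i\frac1{r_i'}+Ch^2,
\]
where $c(r')$ does not depend on $s$. Put $\mathbf E=\nabla G*\nu$. Since $\int\varphi\,d\Theta_{s\#}\nu=\int(D\Theta_s\mathbf E)\cdot(\nabla\varphi)\circ\Theta_s$, duality gives
\[
\|\Theta_{s\#}\nu\|_{-1}^2\le\int\frac{|D\Theta_s\mathbf E|^2}{\det D\Theta_s}\le\|\nu\|_{-1}^2+sw_1+Cs^2\|\nu\|_{-1}^2 .
\]
Here $|w_1|\le C\|\nu\|_{-1}^2$, and necessarily $w_1=\partial_s\mathscr W(X_s,Y_s)|_{s=0}$.

It remains to show that $\eps^{-1}\langle\|\nu\|_{-1}^2\rangle_{\Gamma_X}\le C\cR$. For an electron, $1/d_a'\le1/d_a(Y)+1/D_X(y_a)$. For an ion, either $d_j'\ge d_j(X)/3$, or its nearest neighbor is an electron in $B(x_j,d_j(X)/3)$. These last balls are disjoint. Therefore
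\[
\frac1{\eps N^2}\sum_i\frac1{r_i'}\le C\Big(\alpha+\sigma(X)+\sigma(Y)+\frac1{\eps N^2}\sum_a\frac1{D_X(y_a)}\Big).
\]
Take expectations and use \eqref{holder} and \eqref{apriori}.
\end{proof}

For a vector field $v$, define the Maxwell stress form and the total stress by
\begin{gather*}
T_v(a,a')=\tfrac12\big(a\cdot Dv\,a'+a'\cdot Dv\,a-(a\cdot a')\dv v\big),\\
\mathcal S(v,V)=\int\big(\eps T_v(\nabla V,\nabla V)-\Pi(V)\dv v\big).
\end{gather*}

\begin{prop}\label{force}
Let $\tilde u$ be the rigid modification of $u$ on the balls $B(x_j,r_j)$. Then, for every $X\in\mathcal O$,
\[
|b(X)-\mathcal S(\tilde u,V)|\le C\sqrt\delta\,\cR(X).
\]
\end{prop}

\begin{proof}
The radii $r_j$ remain admissible for $X_s$, and $\mu_{X_s}^r=\Theta_{s\#}\mu_X^r$. Take $\Phi=V\circ\Theta_s^{-1}$. A change of variables gives
\begin{align*}
\cJ_{X_s,r}(\Phi)&=\int V\,d\mu_X^r-\int\Big(\Pi(V)+\frac\eps2|D\Theta_s^{-\top}\nabla V|^2\Big)\det D\Theta_s\\
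&\ge\cJ(V)+s\,\mathcal S(\tilde u,V)-Cs^2Q(V).
\end{align*}
Also $Q(\Phi)\le CQ(V)\le C\cR(X)$, and $\cR(X_s)\le C\cR(X)$ by Lemma \ref{concave}. Apply \eqref{dual} at $X_s$ and Lemma \ref{energy} at $X$. We get
\[
U(X_s)\ge U(X)+s\,\mathcal S(\tilde u,V)-C(s^2+\delta)\cR(X).
\]
Compare this with Lemma \ref{concave} at $s=\pm\sqrt\delta$.
\end{proof}

\section{The N-Body Limit}\label{s:limit}

Let $(\rho,u,\phi)$ be as in Theorem \ref{main}. Put
\[
n=\Pi'(\phi),\qquad \bar\rho=n-\eps\Delta\phi,\qquad \dot\phi=\partial_t\phi+u\cdot\nabla\phi .
\]
For small $\omega$, $n$ stays in a fixed compact subset of $(0,\infty)$. Moreover $\|\bar\rho-\rho\|_{C^1_{t,x}}\le C\omega$, so the residual $e=\partial_t\bar\rho+\dv(\bar\rho u)$ satisfies $\|e\|_\infty\le C\omega$. With $b$ computed for the field $u(t,\cdot)$, define
\[
\mathcal G(t,X)=b(X)-\int\dot\phi\,d\mu_X+\int\bar\rho\,\partial_t\phi .
\]
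The next lemma takes the place of the commutator estimate of \cite{Se} used in \cite{BCY}.

\begin{lem}\label{key}
There is $C_1$ such that $\cU^+:=\cU+C_1\delta\ge0$ and, for all $t\le T$ and $X\in\mathcal O$,
\[
|\mathcal G|+\|\mu_X-\rho\|_*^2+\|m_X-\Pi_*'(\phi)\|_*^2\le C\big(\cU^++\sqrt\delta+\omega^2\big).
\]
\end{lem}

\begin{proof}
We argue in three steps. Put $w=V-\phi$ and
\[
\cD=\cJ(V)-\cJ(\phi)=\int f(m|n)+\frac\eps2\|\nabla w\|_2^2 .
\]

\textbf{1}. \textit{Coercivity}. Since $\|\mu_X-\mu_X^r\|_*\le Ch\le C\delta$, Lemma \ref{energy} gives $\cU=\cD-\Sigma+O(\delta\cR)$. Apply Lemmas \ref{smear} and \ref{FdL} to $m'=m-\eps\Delta\phi$, for which $\mu_X^r-m'=-\eps\Delta w$ and $M(m')\le C\cR$. With \eqref{self}, they give
\[
\cD-\Sigma\ge\frac\eps2\|\nabla w\|_2^2-\Sigma\ge c\,\Sigma-C\delta\cR .
\]
It follows that $\cU\ge c\cD-C\delta\cR$. As $\cR\le\cU+C$, we can choose $C_1$ so that
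\begin{equation}\label{coer}
\cD\le C\cU^+,\qquad \cR\le C(1+\cU^+).
\end{equation}
Let $A=\{|m-n|>n/2\}$. By \eqref{rel} and the bound $\|m-n\|_1\le C$,
\begin{equation}\label{bad}
|A|+\int_A|m-n|\le C\cD,\qquad \|m-n\|_1\le C\sqrt\cD .
\end{equation}
The bounds on the two distances now follow from Lemma \ref{energy} and the identity
\begin{equation}\label{diff}
\mu_X^r-\bar\rho=m-n-\eps\Delta w .
\end{equation}

\textbf{2}. \textit{Expansion of the stress}. Since $\Pi(V)=P(m)$, we have
\[
\mathcal S(v,V)=\mathcal S(v,\phi)+\mathcal L(v)+\int\big(\eps T_v(\nabla w,\nabla w)-P(m|n)\dv v\big),
\]
where
\[
\mathcal L(v)=\int\big(2\eps T_v(\nabla\phi,\nabla w)-P'(n)(m-n)\dv v\big).
\]
For $v=\tilde u$, the quadratic integral is $O(\cD)$ by \eqref{rel}. The matrix $D(\tilde u-u)$ is bounded and is supported in a set $\Omega$ with $|\Omega|\le CN(\delta h)^3\le C\delta^3$. So replacing $\tilde u$ by $u$ in the first two terms costs at most
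\[
C\int_\Omega\big(1+\eps|\nabla w|+|m-n|\big)\le C(\delta^3+\cD).
\]
By Proposition \ref{force},
\[
b=\mathcal S(u,\phi)+\mathcal L(u)+O(\cD+\sqrt\delta\,\cR).
\]

Integration by parts gives
\[
2\int T_u(\nabla\phi,\nabla w)=-\int(u\cdot\nabla\phi\,\Delta w+u\cdot\nabla w\,\Delta\phi),\qquad \mathcal S(u,\phi)=\int\bar\rho\,u\cdot\nabla\phi .
\]
Put $k=\partial_t\Delta\phi+\dv(u\Delta\phi)$. This function is bounded and has mean zero. Using \eqref{diff} to compute $\int\dot\phi\,d\mu_X^r$, we find
\[
\mathcal G=-\int(m-n)\big(\dot\phi+P'(n)\dv u\big)+\eps\int kw+O(\cD+\sqrt\delta\,\cR).
\]
Since $\phi=f'(n)$ and $P'(n)=nf''(n)$,
\[
\dot\phi+P'(n)\dv u=f''(n)\big(\partial_tn+\dv(nu)\big)=f''(n)(e+\eps k).
\]
Therefore
\begin{equation}\label{G}
\mathcal G=-\int ef''(n)(m-n)+\eps\int k\big(w-f''(n)(m-n)\big)+O(\cD+\sqrt\delta\,\cR).
\end{equation}

\textbf{3}. \textit{The remaining terms}. The first term in \eqref{G} is $O(\omega^2+\cD)$ by \eqref{bad}. We show that the second is $O(\cD)$. Outside $A$ we have $w=f'(m)-f'(n)$. Hence $|w|\le C_2$ and $|w-f''(n)(m-n)|\le Cf(m|n)$ there.

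If $|A|\le\frac12$, then $(|w|-C_2)_+$ vanishes on at least half of the torus. Poincar\'e's inequality gives
\[
\eps\int_A|w|\le(C_2+1)|A|+\eps\int(|w|-C_2)_+^2\le C\cD ,
\]
and the claim follows from \eqref{bad}.

If $|A|>\frac12$, then $\cD\ge c$. As $k$ has mean zero, the second term is at most $C(\eps\|\nabla w\|_2+\|m-n\|_1)\le C\cD$. In both cases, \eqref{coer} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{1}. By linearity it suffices to compute $\frac d{dt}\mathcal E$ for a pure state $\Psi$. The computation is justified in \S\ref{s:wp}. In each variable $x_j$,
\[
\Big(\partial_t+\frac i\hbar\Big[-\frac{\hbar^2}2\Delta,\,\cdot\,\Big]\Big)\pi_j=-(\partial_tu+u\cdot\nabla u)-Du\,\pi_j+\frac{i\hbar}2\Delta u .
\]
The total energy is conserved. So $U$ enters $\frac d{dt}(\mathcal K+\langle U\rangle)$ only through its commutator with the cross terms of $\mathcal K$, which contributes $\langle b\rangle$. The continuity equation gives
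\[
\frac d{dt}\int\phi\rho_N=\int\dot\phi\,\rho_N+\int\nabla\phi\cdot(J_N-\rho_Nu).
\]
The last integral in $\cU$ has derivative $\int\bar\rho\,\partial_t\phi$. The terms containing $J_N-\rho_Nu$ cancel by the second equation of \eqref{EP}. We are left with
\begin{equation}\label{dE}
\frac d{dt}\mathcal E=\langle\mathcal G\rangle-\frac1N\sum_j\operatorname{Re}\Big(\pi_j\Psi,\Big(Du(x_j)\pi_j-\frac{i\hbar}2\Delta u(x_j)\Big)\Psi\Big)_{L^2}.
\end{equation}

\textbf{2}. The sum in \eqref{dE} is $O(\mathcal K+\hbar^2)$. By Lemma \ref{key}, $\mathcal E^+=\mathcal K+\langle\cU^+\rangle$ is a sum of nonnegative terms, and
\[
\frac d{dt}\mathcal E^+\le C\big(\mathcal E^++\sqrt\delta+\omega^2+\hbar^2\big).
\]
As $\sqrt\delta=\alpha^{1/12}$, Gr\"onwall's inequality gives the bounds on $|\mathcal E|$ and $\mathcal K$. The bounds on the two densities follow from Lemma \ref{key}. Finally, $\|J_N-\rho_Nu\|_*\le C\sqrt{\mathcal K}$ by the Cauchy-Schwarz inequality, which gives the bound on the current.
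\end{proof}

\section{The Massless Electron Limit}\label{s:mass}

Here $\theta=0$, $q=1$ and $N$ is fixed. Let $E(X)$ be the lowest eigenvalue of $H_X+B$. Eigenfunctions are chosen real.

We need regularity in $X$, for which we use Hunziker's distortion \cite{Hu}. For $X$ near a point $X'\in\mathcal O$, conjugate $H_X+B$ by the unitary induced by
\[
y\mapsto y+\sum_j\beta\big((y-x_j')/r\big)(x_j-x_j'),\qquad r\text{ small}.
\]
The electron-ion singularities then stay fixed. All $X$-derivatives of the Coulomb terms are bounded by constants times Coulomb potentials. By Hardy's inequality, the conjugated operator is a $C^2$ function of $X$ with values in $\mathcal B(H^2,L^2)$. Hence $E\in C^2(\mathcal O\setminus\mathcal C_B)$. Locally on this open set, $X\mapsto\psi_X$ is $C^2$ into $L^2$ and continuous into $H^2$.

\begin{proof}[Proof of Theorem \ref{unitary}]
\textbf{1}. \textit{Genericity}. We follow the dimension count of von Neumann and Wigner. Fix a compact $K\subset\mathcal O$. The compact set $\mathcal C_B\cap K$ is upper semicontinuous in $B$. So, for each $\kappa>0$, the potentials for which its $(3N-1)$-dimensional Hausdorff content is less than $\kappa$ form an open set. By Baire's theorem, it suffices to prove that these open sets are dense.

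Let $\psi_1,\psi_2$ be orthonormal ground states. The symmetric functions $\psi_1\psi_2$ and $\psi_1^2-\psi_2^2$ are linearly independent. Otherwise the product of two nonzero ground states would vanish identically, and one of them would vanish on an open set. This contradicts unique continuation on the connected complement of the Coulomb singularities \cite[Theorem XIII.63]{RSi}.

Fix $B$. The set of triples $(X,\psi_1,\psi_2)$ with $X\in K$ is compact. We can therefore choose symmetric $B_1,\dots,B_L\in C^2$ such that the vectors
\[
\Big(\int B_l\,\psi_1\psi_2\Big)_{l\le L},\qquad \Big(\int B_l\,(\psi_1^2-\psi_2^2)\Big)_{l\le L}
\]
are independent for all these triples. By compactness again, the same holds for the ground states of $H_X+B+\sum\tau_lB_l$, for $X\in K$ and small $\tau\in\R^L$.

Suppose that the multiplicity at $(X,\tau)$ is exactly $k\ge2$. Near this point, let $(M_{ij})$ be the matrix of the conjugated operator in a $C^1$ orthonormal frame of its lowest $k$ eigenvectors' span. Nearby points of multiplicity $k$ satisfy $M_{12}=M_{11}-M_{22}=0$. At the base point, $\partial_{\tau_l}M_{ij}=\int B_l\psi_i\psi_j$. So these two equations define a $C^1$ manifold of codimension two.

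The degenerate pairs $(X,\tau)$ thus lie in countably many such manifolds, and have zero $(3N+L-1)$-dimensional measure. By the slicing inequality \cite[2.10.25]{Fe}, almost every $\tau$-slice has zero $(3N-1)$-dimensional measure. This proves (i).

\smallskip
\textbf{2}. \textit{Classical trajectories}. Let $B$ be as in (ii), and consider $\ddot X=-\nabla E(X)$ on $\mathcal O\setminus\mathcal C_B$. We claim that almost every solution exists on $[0,T]$.

By \S\ref{s:wp}, $E$ is the ion repulsion plus a bounded function. So trajectories below a given energy stay in a compact $K\subset\mathcal O$ and have speed at most some $v_1$. Such a trajectory can end only by converging to a point of $\mathcal C_B\cap K$. Cover this set by balls $B(X_i,r_i)$ with $\sum r_i^{3N-1}$ arbitrarily small.

Consider data at a fixed positive distance from $\mathcal C_B\cap K$ whose trajectory ends by time $T$. Each of these trajectories spends time at least $r_i/v_1$ in some $B(X_i,2r_i)$. By Liouville's theorem, the measure of such data is at most $C_NT\sum r_i^{3N-1}$. This proves the claim.

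\smallskip
\textbf{3}. \textit{The fluid limit along a trajectory}. Section \ref{s:pressure} and Lemma \ref{key} remain valid for $H_X+B$. Indeed, $B$ changes energies per particle by at most $N^{-2}\le\delta$. In Lemma \ref{concave} it adds the term $N^{-1}\langle B(Y_s)\rangle$, whose first two derivatives are bounded by $CN\|B\|_{C^2}\le C$. With $U=E/N-\zeta$ and $\pi_j=\dot x_j-u(t,x_j)$, we compute
\[
\frac d{dt}\Big(\frac1{2N}\sum_j|\pi_j|^2+\cU(t,X(t))\Big)=\mathcal G-\frac1N\sum_j\pi_j\cdot Du(x_j)\pi_j .
\]
Lemma \ref{key} and Gr\"onwall's inequality give the estimate in (ii) for $\mu_{X(t)}$, for $\frac1N\sum\dot x_j\delta_{x_j}$ and for the density of $\psi_{X(t)}$.

\smallskip
\textbf{4}. \textit{The adiabatic limit}. This step is the wave packet argument of Hagedorn \cite{Ha}. Let $g_t$ solve
\[
i\partial_tg_t=-\tfrac12\Delta g_t+\tfrac12\,z\cdot D^2E(X(t))z\;g_t,\qquad g_0=g .
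\]
It is a Schwartz function of $z$. Let $I(t)=\int_0^t(\frac12|\dot X|^2-E)$, and set
\[
\varphi_t(X)=\hbar^{-3N/4}g_t\Big(\frac{X-X(t)}{\sqrt\hbar}\Big)e^{i(I(t)+\dot X(t)\cdot(X-X(t)))/\hbar},
\]
cut off smoothly at a small fixed distance from $X(t)$. Taylor's formula gives, uniformly in $t$,
\[
\Big\|\Big(i\hbar\partial_t+\frac{\hbar^2}2\Delta-E\Big)\varphi_t\Big\|_2=o(\hbar),\qquad \|(-i\hbar\nabla-\dot X(t))\varphi_t\|_2=o(1).
\]
Choose the sign of $\psi_X$ continuously along the trajectory. Let $\mathbb H$ be the operator in \eqref{full}, and let $\chi\in C^1([0,T];H^2)$ be antisymmetric in $Y$. The map $X\mapsto H_X$ is strongly continuous on $H^2$, so
\[
(i\hbar\partial_t-\mathbb H)\big[\varphi_t(\psi_X+\hbar\chi)\big]=\hbar\varphi_t\Big[i\frac d{dt}\psi_{X(t)}-\big(H_{X(t)}+B-E(X(t))\big)\chi\Big]+o(\hbar)
\]
in $L^2$. The derivative of $\psi_{X(t)}$ is orthogonal to $\psi_{X(t)}$, and the eigenvalue is simple. Hence the bracket on the right vanishes for some $\chi\in C([0,T];H^2)$. It can therefore be made uniformly small with $\chi\in C^1([0,T];H^2)$. Duhamel's formula now gives
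\[
\sup_{t\le T}\|\Psi(t)-\varphi_t\psi_X\|_2\to0\qquad\text{as }\hbar\to0 .
\]
Energy conservation bounds $\|\hbar\nabla_X\Psi\|_2$ uniformly in $\hbar$. Thus $\rho_N$, $J_N$ and $m_N$ converge in $\|\cdot\|_*$, uniformly in $t$, to the three quantities estimated in Step 3.
\end{proof}

\section{Well-Prepared Initial Data}\label{s:data}

A subscript $0$ denotes the value at $t=0$.

\begin{lem}
Under the assumptions of Theorem {\rm\ref{main}}, there is a one-body density operator $R_1$ such that $R(0)=R_1^{\otimes N}$ satisfies $\mathcal E(0)\le C(\hbar+\delta+\omega^2)$. Moreover, $\mathcal E^0\le C(\delta+\omega^2)$ on a nonempty open set of $(X^0,v^0)$.
\end{lem}

\begin{proof}
Take $a\in C_c^\infty(B(0,\frac14))$ with $\|a\|_2=1$, and put
\[
R_1=\int_{\T^3}|\chi_z\rangle\langle\chi_z|\,dz,\qquad \chi_z(x)=\sqrt{\rho_0(x)}\,\hbar^{-3/4}a\Big(\frac{x-z}{\sqrt\hbar}\Big)e^{iu_0(z)\cdot(x-z)/\hbar}.
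\]
The density of $R_1$ is exactly $\rho_0$, and $\mathcal K(0)\le C\hbar$.

Let $m_0=\rho_0+\eps\Delta\phi_0$. Since $\|m_0-n_0\|_\infty\le C\omega$, this is a probability density that is bounded away from zero and bounded in $C^1$. Also
\[
\int\mathscr E(X,m_0)\,\rho_0^{\otimes N}(dX)=\|\rho_0-m_0\|_{-1}^2-\frac1N\iint G\rho_0\rho_0\le\eps^2\|\nabla\phi_0\|_2^2 .
\]
Lemma \ref{upper} therefore gives
\begin{align*}
\int\cU(0,X)\,\rho_0^{\otimes N}(dX)&\le\int\big(f(m_0)+\Pi(\phi_0)-\phi_0\rho_0+\eps|\nabla\phi_0|^2\big)+C\delta\\
&=\int f(m_0|n_0)+C\delta\le C(\omega^2+\delta).
\end{align*}
This proves the first claim. The second follows because $\cU(0,\cdot)$ is continuous on $\mathcal O$.
\end{proof}

\section{Well-Posedness Theory}\label{s:wp}

In this section all parameters are fixed, and constants may depend on them. By the Kato-Rellich theorem, $H_X$ and the operator in \eqref{full} are self-adjoint on $H^2$. The Coulomb attraction is infinitesimally form bounded, uniformly in $X$. So $\Gamma_X$ exists, and its kinetic energy is bounded uniformly in $X$.

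\begin{lem}
The function $U_e(X)=U(X)-\frac1{\eps N^2}\sum_{i<j}G(x_i-x_j)$ is bounded and Lipschitz. Consequently $\mathscr H$ is self-adjoint on $H^2(\T^{3N})$, with form domain $H^1(\T^{3N})$.
\end{lem}

\begin{proof}
Using $\Gamma_X$ as a trial state at $X'$ gives
\[
U_e(X')-U_e(X)\le\frac1{\eps N}\sum_j\big((G*m_X)(x_j)-(G*m_X)(x_j')\big).
\]
Hardy's inequality gives $\|\nabla G*m_X\|_\infty\le C\|\sqrt{m_X}\|_{H^1}^2$. By the Hoffmann-Ostenhof inequality $h^2\|\nabla\sqrt{m_X}\|_2^2\le2\mathcal T(\Gamma_X)$, this is bounded uniformly in $X$. Exchanging $X$ and $X'$ proves the Lipschitz bound. The Kato-Rellich theorem gives the rest.
\end{proof}

Thus \eqref{vN} has the unique global solution $R(t)=e^{-it\mathscr H/\hbar}R(0)e^{it\mathscr H/\hbar}$. It remains to justify \eqref{dE}. The function $U$ is differentiable almost everywhere, and $|\nabla U|\le C\sum_{i<j}|x_i-x_j|^{-2}$. By Hardy's inequality, for $\Psi\in H^1$,
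\[
-\int U\sum_j\dv_{x_j}\big(u(x_j)|\Psi|^2\big)\,dX=\int b\,|\Psi|^2\,dX ,
\]
and both sides are continuous on $H^1$. This is the commutator identity used in \eqref{dE}. For data in $H^2$, the expectations of the first-order operators in $\mathcal E$ are differentiable in time, and \eqref{dE} follows. Every term in its time-integrated form is a continuous quadratic form on $H^1$. The identity therefore extends by density to data in $H^1$, and by linearity to all density operators of finite kinetic energy.

\end{document}
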